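\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\mE}{{\mathbb E}}
\newcommand{\mZ}{{\mathbb Z}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Perfect simulation for planar random cluster models]{Perfect simulation for planar random cluster and Potts models with $q\le 4$ at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1\le q\le 4$ we prove that the Glauber dynamics of the random cluster model mixes in polynomial time on every planar graph, for every choice of the edge parameters. We also prove that on every periodic tessellation of the plane the random cluster measure is unique, the critical point included. This gives perfect simulation at all temperatures, in particular for the Potts models with three and four colors.
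\end{abstract}

\maketitle

The random cluster measure on a graph $G=(V,E)$ depends on edge parameters $p_e$ and on a cluster weight $q$. De Santis and Maffei \cite{DM} showed how to simulate it perfectly on the graph of a tessellation, for $q>1$, when the $p_e$ are close to $0$ or close to $1$.

Some restriction is needed at intermediate temperatures, because of first order phase transitions. On an infinite graph such a transition destroys uniqueness of the measure. On a finite graph it can make the dynamics exponentially slow. On general graphs these transitions occur for every $q>2$.

The purpose of this paper is to show that for $q\le4$ they never occur in the plane. Let $q\in[1,4]$ be real. In Theorem~\ref{teo:mixing} we prove that \emph{on every planar graph with $m$ edges and arbitrary parameters $p_e$, the Glauber dynamics mixes in $O(m^4)$ steps}. The same holds on every fixed orientable surface. In Theorem~\ref{teo:unique} we prove that \emph{on every periodic tessellation of the plane with periodic parameters, the free and wired measures coincide}. No self-duality, integrability or symmetry beyond periodicity is assumed. The range of $q$ is optimal. For every $q>4$, at the critical point, the measure on $\mZ^2$ is not unique \cite{DGHMT} and the dynamics on the square torus is exponentially slow \cite{GL1}.

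Here is an outline of the argument. A planar configuration is a collection of loops, each of weight $\sqrt q$. In Section~\ref{sec:poly} we attach to every edge the spanning tree polynomial of the complete graph $K_4$ and glue these polynomials together. The result is a Lorentzian polynomial. Its coefficients include the weights of the model with $q=4$, together with weights of configurations with defects. Raising all coefficients to a power in $(0,1]$ preserves the Lorentzian property, and this reaches every $q\in(1,4]$. In Sections~\ref{sec:transport} and~\ref{sec:mixing} we deduce a Poincar\'e inequality. We also find that the covariance of two edges is bounded by the probability that one loop visits both. In Section~\ref{sec:unique} we show that a mixture of two phases would violate this bound.

Section~\ref{sec:simulation} describes the simulation algorithms. The last section treats the Potts model and the approximation of the partition function.

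We now recall earlier work. Perfect simulation by coupling from the past is due to Propp and Wilson \cite{PW}. Harel and Spinka \cite{HS} showed that for the infinite random cluster model it works whenever the measure is unique. On arbitrary finite graphs, polynomial algorithms were given for $q=2$ in \cite{JS,GuJ} and for $q\le1$ in \cite{ALOV}. For $q>2$ the problem is \#BIS-hard \cite{GJ1}, and a recent algorithm takes time $\exp(\tilde O(m^{1/3}))$ \cite{LY}. The hardness results for planar graphs in \cite{GJ2} do not cover the ferromagnetic case. On boxes of $\mZ^2$ with constant $p$, rapid mixing off the critical point is proved in \cite{Ul,BS}. At the critical point, \cite{GL1,GL2} give a polynomial bound for $q=3$ and quasi-polynomial bounds for $1<q\le4$. Uniqueness at the critical point for $q\le4$ is proved for $\mZ^2$ in \cite{DST} (see also \cite{GlL}) and for isoradial graphs in \cite{DLM}. For general periodic planar graphs uniqueness was known off the critical point \cite{DRT} and for $q=2$ \cite{Ra}. We know of no earlier polynomial algorithm for the three color Potts model on general planar graphs.

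Several tools are borrowed. The loop representation is that of \cite{BKW}, and the theory of Lorentzian polynomials comes from \cite{BH,ALOV}. The recursive transport of Section~\ref{sec:transport}, controlled by a quadratic form, is a device that we recall from work on common bases of two matroids \cite{OA}. We claim no credit for it, and we prove the version that we need.

\section{Some notation on graphs}

Graphs may have multiple edges. Two edges are in the same \emph{block} if they are equal or lie on a common cycle. This is an equivalence relation.

A \emph{periodic tessellation} is a connected graph drawn in the plane without crossings and in a locally finite way, invariant under the translations of $\mZ^2$, in which every face is the interior of a cycle. The periodic two-dimensional simplicial graphs of \cite{DM} are examples. The words \emph{periodic}, \emph{invariant} and \emph{ergodic} refer to these translations.

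For $\omega\in\{0,1\}^E$ an edge $e$ is \emph{open} if $\omega_e=1$, and \emph{closed} otherwise. \emph{Clusters} are the components of the graph of open edges. In a plane graph, \emph{dual clusters} are the components formed by the duals of closed edges. For a function $\psi$ of $\omega$, we write $\nabla_e\psi$ for its value with $\omega_e=1$ minus its value with $\omega_e=0$.

\section{The random cluster measure}\label{sec:measure}

\subsection{Definitions and known facts}

Let $q\ge1$, $p_e\in(0,1)$ and $v_e=p_e/(1-p_e)$. On a finite graph the random cluster measure is
$$
\phi(\omega)=\frac1{Z_G}\,q^{k(\omega)}\prod_e v_e^{\omega_e},
$$
where $k(\omega)$ is the number of clusters. It is a product over the blocks of $G$. Given the other edges, the odds that $e$ is open are
\begin{equation}\label{eq:DLR}
v_e\ \text{ if other open edges join the ends of }e,\qquad v_e/q\ \text{ otherwise.}
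\end{equation}
For $q=1$ the edges are independent and our results are trivial, so in the proofs we take $q>1$.

Let $G$ be a periodic tessellation with periodic parameters. For a finite $\Lambda\subset E$, let $\partial\Lambda$ be the set of vertices incident both to $\Lambda$ and to its complement. For a partition $\xi$ of $\partial\Lambda$, let $\phi^\xi_\Lambda$ be the measure on $\Lambda$ with each class of $\xi$ identified to a point. A configuration outside $\Lambda$ defines such a partition through its open paths. The finest and coarsest partitions give the \emph{free} and \emph{wired} measures $\phi^0_\Lambda,\phi^1_\Lambda$, with limits $\phi^0,\phi^1$. A measure on $\{0,1\}^E$ is \emph{DLR} if it satisfies \eqref{eq:DLR}. Its conditional law on $\Lambda$, given the configuration $\xi$ outside, is then $\phi^\xi_\Lambda$.

We use the following facts. The first three are standard. They are proved for $\mZ^d$ in \cite[Chapters 3--6]{Gr}, and the proofs carry over to periodic tessellations.

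\begin{enumerate}[(F1)]
\item The finite volume measures, $\phi^0$ and $\phi^1$ satisfy the FKG inequality. The measure $\phi_\Lambda^\xi$ increases stochastically as $\xi$ gets coarser. Every DLR measure lies between $\phi^0$ and $\phi^1$.
\item The ergodic components of an invariant DLR measure are DLR. A DLR measure with no infinite cluster equals $\phi^0$, and one with no infinite dual cluster equals $\phi^1$.
\item Let $\phi^0_t,\phi^1_t$ be the measures with parameters $tv_e$. Then $\phi^1_t\le_{st}\phi^0_{t'}$ for $t<t'$.
\item Under an invariant measure whose one-edge conditional probabilities are bounded away from $0$ and $1$, there is at most one infinite cluster and at most one infinite dual cluster \cite{BK}.
\item No invariant measure satisfying the FKG inequality has almost surely both a unique infinite cluster and a unique infinite dual cluster (\cite{Sh}; see \cite[Theorem 1.5]{DRT}).
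\end{enumerate}

\subsection{Loop systems}

A \emph{loop system} is a finite set $E$, in which each $e\in E$ has four \emph{ports} numbered $1$ to $4$, together with a perfect matching of all the ports. The matched pairs are called \emph{links}. Given $\omega\in\{0,1\}^E$, we join the ports of $e$ in the pairs $12,34$ if $\omega_e=1$, and in the pairs $14,23$ if $\omega_e=0$. These pairs and the links form $\ell(\omega)$ loops. Changing one coordinate changes $\ell$ by at most $1$. We write $s\sim j$ for the event that some loop contains a port of $s$ and a port of $j$.

For $r_e\in(0,1)$, let $P_r$ be the product measure with $P_r(\omega_e=1)=r_e$. For $n\in(1,2]$ define the \emph{loop measure}
$$
\mu(\omega)=\frac1Z\,n^{\ell(\omega)}P_r(\omega),
\qquad\text{and put}\quad \sigma_e=r_e(1-r_e)\le\tfrac14 .
$$

Now let $G$ be a finite graph without isolated vertices, drawn on an orientable surface of genus $g$. Thicken each edge to a ribbon, whose four corners are its ports. Link the adjacent ports of consecutive ribbons around each vertex. Number the ports so that an open edge pairs them along the sides of its ribbon, and a closed edge pairs them across its ends.

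The loops are then the boundary components of the thickened open subgraph. Euler's formula gives $|V|-|\omega|+\ell(\omega)=2k(\omega)-2\gamma(\omega)$, where $\gamma(\omega)\in[0,g]$ is the total genus of this thickened subgraph. With $n=\sqrt q$ and $r_e/(1-r_e)=v_e/n$ we obtain
\begin{equation}\label{eq:euler}
\phi(\omega)\propto q^{\gamma(\omega)}\mu(\omega).
\end{equation}
In particular $\phi=\mu$ when $G$ is planar.

\section{A Lorentzian polynomial for loop systems}\label{sec:poly}

Lorentzian polynomials form a class of homogeneous polynomials with nonnegative coefficients. We use only the following properties, all from \cite{BH}.

\begin{enumerate}[(L1)]
\item The sum of the monomials of the spanning trees of a connected graph is Lorentzian (Theorem 3.10).
\item The class is closed under products, derivatives in nonnegative directions, and multiplication of variables by nonnegative numbers (Corollaries 2.32 and 2.11, Theorem 2.10).
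\item If $\sum_Sc(S)w^S$ is multi-affine and Lorentzian, so is $\sum_Sc(S)^\alpha w^S$ for $0<\alpha\le1$ (Proposition 3.25; see also \cite{ALOV}).
\item A Lorentzian quadratic form has at most one positive eigenvalue.
\item A multi-affine Lorentzian polynomial is a limit of multi-affine Lorentzian polynomials in which all square-free monomials of the same degree have positive coefficients (Definition 2.1 and Corollary 3.5).
\end{enumerate}

For two variables $w,w'$, let $D_{w,w'}$ be the operator that applies $\partial_w+\partial_{w'}$ and then sets $w=w'=0$. By (L2) it preserves the class.

Let $|E|=m$ and give each $e\in E$ two variables $x_e,y_e$. In a square-free monomial we say that $e$ is \emph{open} if only $x_e$ occurs, \emph{closed} if only $y_e$ occurs, \emph{full} if both occur and \emph{empty} if neither occurs. Let $F$ be multi-affine and homogeneous of degree $m$. We write $f(\omega)$ for the coefficient of the monomial described by $\omega\in\{0,1\}^E$. For $s\ne j$ and $a\in\{0,1\}^{E\setminus\{s,j\}}$, we write $f_{s,j}(a)$ for the coefficient of the monomial in which $s$ is empty, $j$ is full and the rest is given by $a$.

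In a loop system, using the pairs prescribed by $a$ and none at $s$ and $j$ produces some number $\ell_0(a)$ of loops, and four arcs joining the eight ports of $s$ and $j$. We have $s\sim j$ exactly when some arc joins $s$ to $j$, so this event depends only on $a$.

\begin{prop}\label{prp:poly}
For every loop system and every $n\in(1,2]$ there is a multi-affine Lorentzian polynomial $F$ of degree $m$ such that
$$
f(\omega)=\mu(\omega),\qquad
f_{s,j}(a)=\frac{\sigma_j}{Z}\,P_r(a)\,n^{\ell_0(a)+2}\,\mathbf 1_{s\sim j}.
$$
\end{prop}

\begin{proof}
Give a variable to each port. If $z_1,\dots,z_4$ are the variables of the ports of $e$, put
\begin{align*}
T_e={}&\sum_{i<j<k}z_iz_jz_k+x_e(z_1+z_2)(z_3+z_4)\\
&+y_e(z_1+z_4)(z_2+z_3)+x_ey_e(z_1+z_2+z_3+z_4).
\end{align*}
This is the spanning tree polynomial of $K_4$, where $z_1,\dots,z_4$ are the consecutive edges of a four-cycle and $x_e,y_e$ are the diagonals. Apply to $\prod_eT_e$ the operators $D_{z,z'}$ of all $2m$ links $\{z,z'\}$. By (L1) and (L2), the result is a multi-affine Lorentzian polynomial of degree $3m-2m=m$ in the variables $x_e,y_e$.

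Its coefficient at a monomial counts the ways to mark exactly one port of every link, subject to three rules. An open or closed element has one marked port in each of its two pairs. An empty element has three marked ports. A full element has one marked port.

Thus marked and unmarked ports alternate along every loop and every arc. Each loop and each arc has two markings, and an arc has exactly one marked end. So the coefficient of $\omega$ is $2^{\ell(\omega)}$.

Let $s$ be empty and $j$ full. The number of arcs from $s$ to $j$ is $0$, $2$ or $4$. If it is $0$, then $s$ has two marked ports, which is not allowed. If it is $2$, both these arcs must be marked at $s$, and the other two arcs give $4$ choices. If it is $4$, there are $4$ choices for the arc marked at $j$. Hence the coefficient is $2^{\ell_0(a)+2}\mathbf 1_{s\sim j}$.

Now apply (L3) with $2^\alpha=n$. Finally multiply $x_e$ by $r_e$ and $y_e$ by $1-r_e$, and divide by $Z$.
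\end{proof}

Every $\omega$ extending $a$ has $\ell(\omega)\ge\ell_0(a)+1$. Therefore, for every function $\chi\ge0$,
\begin{equation}\label{eq:defect}
\sum_af_{s,j}(a)\,\mE_{P_r}[\chi\mid a]\le n\,\sigma_j\,\mE_\mu[\chi\,\mathbf 1_{s\sim j}].
\end{equation}

\section{A transport inequality}\label{sec:transport}

\begin{prop}\label{prp:transport}
Let $F$ be a multi-affine Lorentzian polynomial of degree $m$ in the variables $x_e,y_e$, such that $\mu(\omega)=f(\omega)$ is a probability measure. Let $s\in E$, and let $\psi$ be a function which does not depend on $\omega_s$. Then
$$
|\Cov_\mu(\omega_s,\psi)|\le\Var_\mu(\omega_s)^{1/2}\sum_{j\ne s}
\Big(\sum_af_{j,s}(a)\Big)^{1/2}\Big(\sum_af_{s,j}(a)\,(\nabla_j\psi(a))^2\Big)^{1/2}.
$$
\end{prop}

\begin{proof}
Both sides are continuous in $F$, so by (L5) we may assume that all coefficients are positive. Write $E\setminus\{s\}=\{1,\dots,m-1\}$, $D_i=D_{x_i,y_i}$ and $\mu_b=\mu(\omega_s=b)$.

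For $0\le k\le m-1$ and $a\in\{0,1\}^k$, let $F_a$ be obtained from $F$ as follows: for each $i\le k$, differentiate in $x_i$ if $a_i=1$ and in $y_i$ if $a_i=0$. Put
$$
L_a=\Big(\prod_{i>k}D_i\Big)F_a,\qquad
W^l_a=\Big(\prod_{i>k,\ i\ne l}D_i\Big)F_a\Big|_{x_l=y_l=0}\quad(l>k).
$$
These are a linear and a quadratic form. Their variables are $x_s$, $y_s$ and the $k$ variables of the elements $1,\dots,k$ that were not differentiated.

We construct real vectors $d_a$, indexed by these variables, such that $L_a(d_a)=0$. For $k=0$ we have $L_\varnothing=\mu_1x_s+\mu_0y_s$, and we take $d_\varnothing=(\mu_0,-\mu_1)$. Then
\begin{equation}\label{eq:root}
-W^l_\varnothing(d_\varnothing)=\Var_\mu(\omega_s)\sum_af_{l,s}(a).
\end{equation}

Suppose that $d_a$ has been constructed, and let $j=k+1\le m-1$. The quadratic form $H=(\prod_{i>j}D_i)F_a$ is Lorentzian. It can be written as
$$
H=W^j_a+x_jL^1+y_jL^0+z_a\,x_jy_j ,
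$$
where $L^0+L^1=L_a$, and $z_a>0$ is the sum of $f_{s,j}$ over the configurations extending $a$. Put $t_a=L^1(d_a)/z_a$, so that $L^0(d_a)=-z_at_a$.

List the coordinates $x_j,y_j$ last. The form $H$ is positive at $(0,1,1)$, and the vector $(d_a,t_a,-t_a)$ is $H$-orthogonal to $(0,1,1)$. By (L4), $H(d_a,t_a,-t_a)\le0$. This says
\begin{equation}\label{eq:sign}
z_at_a^2\le-W^j_a(d_a).
\end{equation}

The two extensions of $a$ have $L_{a1}=L^1+z_ay_j$ and $L_{a0}=L^0+z_ax_j$. We obtain $d_{a1}$ by adding to $d_a$ the coordinate $y_j=-t_a$, and $d_{a0}$ by adding $x_j=t_a$. Then $L_{a1}(d_{a1})=L_{a0}(d_{a0})=0$, as required.

For $l>j$ write
$$
\Big(\prod_{i>j,\ i\ne l}D_i\Big)F_a\Big|_{x_l=y_l=0}=C+x_jC_1+y_jC_0+x_jy_jC_2,
$$
where $C,C_0,C_1,C_2$ do not contain $x_j,y_j$. Then $W^l_a=C_0+C_1$, $W^l_{a1}=C_1+y_jC_2$ and $W^l_{a0}=C_0+x_jC_2$. The two new coordinates are opposite, so
$$
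W^l_{a0}(d_{a0})+W^l_{a1}(d_{a1})=W^l_a(d_a).
$$
Sum \eqref{eq:sign} over $a$, apply this identity repeatedly, and use \eqref{eq:root}. For every $j$ we get
\begin{equation}\label{eq:energy}
\sum_{a\in\{0,1\}^{j-1}}z_at_a^2\le\Var_\mu(\omega_s)\sum_af_{j,s}(a).
\end{equation}

Finally let $a\in\{0,1\}^{m-1}$. Write $a_{<j}$ for its first $j-1$ coordinates, and $a_{-j}$ for all its coordinates except the $j$-th. The equation $L_a(d_a)=0$ reads
$$
\mu_0\,\mu(a,\omega_s=1)-\mu_1\,\mu(a,\omega_s=0)=\sum_j(2a_j-1)\,t_{a_{<j}}\,f_{s,j}(a_{-j}).
$$
Multiplying by $\psi(a)$ and summing over $a$ gives
$$
\Cov_\mu(\omega_s,\psi)=\sum_j\sum_{a_{-j}}t_{a_{<j}}\,f_{s,j}(a_{-j})\,\nabla_j\psi(a_{-j}).
$$
Apply the Cauchy--Schwarz inequality to each inner sum, and use \eqref{eq:energy}.
\end{proof}

\begin{corollary}\label{cor:cov}
For every loop measure with $n\in(1,2]$ and all $s\ne j$,
$$
|\Cov_\mu(\omega_s,\omega_j)|\le\tfrac14\,\mu(s\sim j).
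$$
\end{corollary}

\begin{proof}
Take $F$ from Proposition~\ref{prp:poly} and $\psi=\omega_j$. Only the term $j$ survives. By \eqref{eq:defect}, each of its two sums is at most $\mu(s\sim j)/2$. Also $\Var_\mu(\omega_s)\le1/4$.
\end{proof}

\section{Mixing of the dynamics}\label{sec:mixing}

For a measure $\pi$ on $\{0,1\}^E$ put
$$
\mathcal D_\pi(\psi)=\sum_{e}\mE_\pi\big[\Var_\pi(\psi\mid\omega_{E\setminus\{e\}})\big].
$$

\begin{prop}\label{prp:poincare}
Every loop measure with $n\in(1,2]$ satisfies $\Var_\mu(\psi)\le4m^2\,\mathcal D_\mu(\psi)$ for all $\psi$.
\end{prop}

\begin{proof}
Put $\mathcal E_j=\sigma_j\,\mE_\mu[(\nabla_j\psi)^2]$. Fix $s$, and let $\bar\psi$ be the average of $\psi$ over $\omega_s$ under $P_r$. Then $\psi=\bar\psi+(\omega_s-r_s)\nabla_s\psi$.

By Jensen's inequality, $(\nabla_j\bar\psi(a))^2\le\mE_{P_r}[(\nabla_j\psi)^2\mid a]$. Proposition~\ref{prp:transport} and \eqref{eq:defect} therefore give
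$$
|\Cov_\mu(\omega_s,\bar\psi)|\le\Var_\mu(\omega_s)^{1/2}\sum_{j\ne s}(n\sigma_s)^{1/2}(n\mathcal E_j)^{1/2}
\le\Var_\mu(\omega_s)^{1/2}\sum_{j\ne s}\mathcal E_j^{1/2}.
$$
Given the other coordinates, each value of $\omega_s$ has probability at most $n$ times its probability under $P_r$. Hence $\mE_\mu[(\omega_s-r_s)^2(\nabla_s\psi)^2]\le2\mathcal E_s$. Combining the two bounds,
$$
\Var_\mu\big(\mE_\mu[\psi\mid\omega_s]\big)=\frac{\Cov_\mu(\omega_s,\psi)^2}{\Var_\mu(\omega_s)}
\le\Big((2\mathcal E_s)^{1/2}+\sum_{j\ne s}\mathcal E_j^{1/2}\Big)^2\le(m+1)\sum_j\mathcal E_j .
$$

Given $\omega_s$, the other coordinates follow the loop measure of a system with $m-1$ elements. That system is obtained by splicing the links along the two pairs of $s$; any loops closed in this way contribute a constant factor. The law of total variance and induction on $m$ now give
$$
\Var_\mu(\psi)\le\frac{m(m+3)}2\sum_j\mathcal E_j\le2m^2\sum_j\mathcal E_j.
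$$

The conditional odds of $\omega_j=1$ are $\theta r_j/(1-r_j)$ for some $\theta\in[1/2,2]$. So the conditional variance of $\omega_j$ is $\sigma_j\theta/(1-r_j+\theta r_j)^2\ge\sigma_j/2$. It follows that $\sum_j\mathcal E_j\le2\mathcal D_\mu(\psi)$.
\end{proof}

One step of the \emph{Glauber dynamics} chooses an edge uniformly and resamples it according to \eqref{eq:DLR}.

\begin{theorem}\label{teo:mixing}
Let $1\le q\le4$. Let $G$ be a graph with $m$ edges drawn on an orientable surface of genus $g$, with arbitrary parameters $p_e\in(0,1)$. The Glauber dynamics has spectral gap at least $1/(4q^gm^3)$. From any initial configuration, its total variation distance from $\phi$ after $2T$ steps is at most
$$
m\,e^{-T/m}+2^m\exp\big(-T/(4q^gm^3)\big).
$$
In particular the mixing time is $O(q^gm^4)$, with an absolute constant.
\end{theorem}

\begin{proof}
A variance, and each term of $\mathcal D_\pi$, is the minimum of $\mE_\pi[(\psi-\chi)^2]$ over a space of functions $\chi$ that does not depend on $\pi$. By \eqref{eq:euler}, the maximum of $\phi/\mu$ is at most $q^g$ times its minimum. Proposition~\ref{prp:poincare} thus gives $\Var_\phi(\psi)\le4q^gm^2\mathcal D_\phi(\psi)$. The Dirichlet form of the dynamics is $\mathcal D_\phi/m$, which proves the bound on the gap.

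With probability at least $1-me^{-T/m}$, every edge is chosen during the first $T$ steps. Condition on such a sequence of choices. Each probability prescribed by \eqref{eq:DLR} is within a factor $2$ of the corresponding probability under $P_r$. Looking at the last update of each edge, we see that the law at time $T$ is at most $2^mP_r$. Likewise $\phi\ge2^{-m}P_r$.

So the law at time $T$ has density at most $4^m$ with respect to $\phi$, and this density has $L^2(\phi)$ norm at most $2^m$. The transition operator is an average of orthogonal projections, so it has no negative eigenvalues. The gap bound applied to the next $T$ steps completes the proof.
\end{proof}

\section{Uniqueness on periodic tessellations}\label{sec:unique}

In this section $G$ is a periodic tessellation with periodic parameters. To use Corollary~\ref{cor:cov} we must first exclude invariant DLR measures with infinite loops. This step works for every $q>1$.

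\subsection{Invariant DLR measures}

Let $Q$ be the set of edges of the faces meeting $(-R,R)^2$. Let $B$ be the set of edges which share a vertex with an edge of $Q$, and fix $e_0\in Q$. No vertex of $Q$ belongs to $\partial B$. Hence $Q$ lies in a single block, even after identifications in $\partial B$.

Call two partitions $\zeta,\zeta'$ of $\partial B$ \emph{comparable} if the restrictions to $Q$ of $\phi_B^\zeta$ and $\phi_B^{\zeta'}$ are stochastically ordered. Let $\zeta\vee\zeta'$ be their finest common coarsening.

\begin{lemma}\label{lem:strict}
There is $\delta=\delta(B)>0$ such that, whenever $\zeta$ and $\zeta'$ are not comparable,
$$
\phi_B^{\zeta\vee\zeta'}(\omega_{e_0}=1)\ge\max\{\phi_B^{\zeta}(\omega_{e_0}=1),\ \phi_B^{\zeta'}(\omega_{e_0}=1)\}+\delta .
$$
\end{lemma}

\begin{proof}
Consider the effect of merging two classes of a partition. Join them by an extra edge $f$. The measures before and after merging are obtained by conditioning $f$ to be closed and open. If $f$ is not in the block of $Q$, the law on $Q$ does not change.

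If $f$ is in that block, some cycle contains $e_0$ and $f$. Condition on all the other edges. By (F1), the conditional covariance of $\omega_{e_0}$ and $\omega_f$ is nonnegative, and so is the covariance of their conditional means. The conditional covariance is positive when exactly the rest of the cycle is open, because $q>1$. So merging strictly increases the probability that $e_0$ is open.

Now pass from $\zeta$ to $\zeta\vee\zeta'$ one merging at a time. If the probability that $e_0$ is open does not increase, then the law on $Q$ is unchanged. In that case $\phi_B^\zeta$ dominates $\phi_B^{\zeta'}$ on $Q$, and the partitions are comparable. The same holds with $\zeta$ and $\zeta'$ exchanged. There are finitely many partitions, so the lemma follows.
\end{proof}

The next proof uses the entropy inequality behind the coupling proof of the four functions theorem \cite{GRST}. Its role is similar to that of cluster swapping in \cite{Sh}.

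\begin{lemma}\label{lem:fkg}
Every ergodic DLR measure $\nu$ satisfies the FKG inequality.
\end{lemma}

\begin{proof}
Let $A_1,A_2$ be increasing cylinder events, and let $\varepsilon>0$. Below, $A$ stands for any of $A_1$, $A_2$ and $A_1\cap A_2$. We write $\operatorname{av}_\tau$ for the average over the translations $\tau$ such that $\tau A_1$ and $\tau A_2$ depend only on $Q$. By the ergodic theorem we can fix $R$ so that
\begin{equation}\label{eq:erg}
\mE_\nu\big|\operatorname{av}_\tau\mathbf 1_{\tau A}-\nu(A)\big|\le\varepsilon .
\end{equation}

The \emph{collar} of $B$ is the set of edges outside $B$ within distance $M$ of it. Call $B$ \emph{settled} if the configuration in the collar determines the partition induced on $\partial B$. By (F4), and since closing $B$ has positive conditional probability, there is almost surely at most one infinite cluster outside $B$. So we can fix $M$ such that $B$ is settled with probability at least $1-\varepsilon/4$.

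Let $\Lambda$ be the set of edges in a very large square. Choose $N\ge c|\Lambda|$ translates $B_1,\dots,B_N$ of $B$ which, together with their collars, are disjoint and contained in $\Lambda$. Here $c>0$ does not depend on $\Lambda$. Order $\Lambda$ by listing first the edges outside these translates, and then $B_1,\dots,B_N$. Each $B_i$ starts with its copy $e_i$ of $e_0$.

Let $\xi,\xi'$ be independent samples of $\nu$ outside $\Lambda$. Extend them to configurations $X,X'$, with laws $\phi^\xi_\Lambda,\phi^{\xi'}_\Lambda$ in $\Lambda$, one edge at a time. At each edge $e$ use the same uniform variable for both, and let $\rho_e,\rho_e'$ be the two conditional probabilities of being open. Both $X$ and $X'$ have law $\nu$. Given the whole past, $e$ is open in $X\vee X'$ and in $X\wedge X'$ with probabilities $\max(\rho_e,\rho'_e)$ and $\min(\rho_e,\rho_e')$.

Let $Y$ be one of these four configurations, restricted to $\Lambda$, and let $\rho^Y_e$ be its conditional probabilities. Let $\pi_e^Y$ be the probability under $\phi^0_\Lambda$ that $e$ is open, given that the earlier edges agree with $Y$. Write $h$ and $\mathrm{kl}$ for the entropy and the relative entropy of Bernoulli laws, and put
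$$
J(Y)=\sum_{e\in\Lambda}\mE\,\mathrm{kl}(\rho^Y_e\,\|\,\pi^Y_e)=-\sum_{e\in\Lambda}\mE\,h(\rho_e^Y)-\mE\log\phi^0_\Lambda(Y)\ \ge0 .
$$
The entropy terms of $X\vee X'$ and $X\wedge X'$ have the same sum as those of $X$ and $X'$. Moreover $\log\phi_\Lambda^0$ is supermodular. Therefore
\begin{equation}\label{eq:entropy}
J(X\vee X')\le J(X)+J(X')\le2|\partial\Lambda|\log q ,
\end{equation}
where the last step uses $J(X)=\mE\log(\phi^\xi_\Lambda(X)/\phi^0_\Lambda(X))$.

Let $\zeta_i,\zeta_i'$ be the partitions of $\partial B_i$ induced by $X,X'$. Suppose that $B_i$ is settled for both, and that these partitions are not comparable. Then $\rho_{e_i}$ and $\rho'_{e_i}$ are the probabilities that $e_i$ is open under $\phi_{B_i}^{\zeta_i}$ and $\phi_{B_i}^{\zeta_i'}$. On the other hand, $\pi_{e_i}^{X\vee X'}$ is at least the corresponding probability under $\phi_{B_i}^{\zeta_i\vee\zeta'_i}$. By Lemma~\ref{lem:strict} and Pinsker's inequality, the relative entropy at $e_i$ is at least $2\delta^2$.

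By \eqref{eq:entropy}, the expected number of such indices $i$ is $O(|\partial\Lambda|)=o(N)$. So for large $\Lambda$ there is an $i$ such that $\zeta_i,\zeta_i'$ are comparable with probability at least $1-\varepsilon$. After a translation we may assume that $B_i=B$.

When the partitions are comparable, the differences $\phi_B^{\zeta_i}(\tau A)-\phi_B^{\zeta_i'}(\tau A)$ have the same sign for all $\tau$. The bound \eqref{eq:erg} is preserved by conditioning on the edges outside $B$. Hence
$$
\mE\operatorname{av}_\tau\big|\phi_B^{\zeta_i}(\tau A)-\phi_B^{\zeta_i'}(\tau A)\big|\le3\varepsilon .
$$
Taking conditional expectations given $\xi$ inside the absolute value, we get
$$
\mE\operatorname{av}_\tau\big|\phi_\Lambda^{\xi}(\tau A)-\nu(A)\big|\le3\varepsilon .
$$
The FKG inequality for $\phi^\xi_\Lambda$ now gives $\nu(A_1\cap A_2)\ge\nu(A_1)\nu(A_2)-9\varepsilon$.
\end{proof}

\begin{prop}\label{prp:mixture}
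Every invariant DLR measure is a convex combination of $\phi^0$ and $\phi^1$. Under it, all loops are almost surely finite.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:fkg}, (F4) and (F5), each ergodic component has either no infinite cluster or no infinite dual cluster. By (F2) it is $\phi^0$ or $\phi^1$. A loop runs between one cluster and one dual cluster, so it is finite if either of them is.
\end{proof}

\subsection{Uniqueness for $q\le4$}

\begin{theorem}\label{teo:unique}
Let $1\le q\le4$, and let $G$ be a periodic tessellation of the plane with periodic parameters $p_e\in(0,1)$. Then $\phi^0=\phi^1$, and this is the only DLR measure.
\end{theorem}

\begin{proof}
Suppose that $\phi^0\ne\phi^1$. Since the two measures are stochastically ordered, there is an edge $s$ with
$$
\Delta=\phi^1(\omega_s=1)-\phi^0(\omega_s=1)>0 .
$$
Consider the loop system of the graph $G/(L\mZ)^2$ on the torus. Let $\mu_L$ be its loop measure with $n=\sqrt q$ and $r_e/(1-r_e)=t_Lv_e/n$. By continuity we can choose $t_L$ so that $\mu_L(\omega_s=1)=\phi^0(\omega_s=1)+\Delta/2$.

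The conditional odds of an edge under $\mu_L$ lie between $t_Lv_e/q$ and $t_Lv_e$. So $t_L$ stays in a compact subset of $(0,\infty)$. Along a subsequence, $t_L\to t$ and $\mu_L$ converges locally to an invariant measure $\nu$, to which (F4) applies.

We check that $\nu$ is DLR for the parameters $tv_e$. If opening $e$ creates a contractible cycle, it raises $\ell$ by one. If it joins two clusters, it lowers $\ell$ by one. In these two cases the odds under $\mu_L$ are $t_Lv_e$ and $t_Lv_e/q$. By (F4), $\nu$-almost surely one of the two cases can be recognized in a bounded region: in the graph without $e$, either the ends of $e$ are connected, or one of them lies in a finite cluster. So \eqref{eq:DLR} holds in the limit.

By (F1), (F3) and the value of $\nu(\omega_s=1)$, we must have $t=1$. Proposition~\ref{prp:mixture} then gives $\nu=(\phi^0+\phi^1)/2$. For every translate $j$ of $s$, the FKG inequality for $\phi^0$ and $\phi^1$ yields
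$$
\Cov_\nu(\omega_s,\omega_j)\ge\Delta^2/4 .
$$

Let $U_K$ be the cylinder event that a loop through a port of $s$ reaches distance $K$ from $s$. If $j$ is far enough from $s$, then $s\sim j$ implies $U_K$. Corollary~\ref{cor:cov} for $\mu_L$ gives in the limit
$$
\Cov_\nu(\omega_s,\omega_j)\le\nu(U_K)/4 .
$$
Hence $\nu(U_K)\ge\Delta^2$ for all $K$. This contradicts the finiteness of the loops in Proposition~\ref{prp:mixture}. So $\phi^0=\phi^1$, and the last assertion follows from (F1).
\end{proof}

\section{Perfect simulation of the random cluster measure at all temperatures}\label{sec:simulation}

We use coupling from the past \cite{PW,HS}. An update of $e$ draws a uniform variable, and opens $e$ if this variable is below the probability given by \eqref{eq:DLR}. Such an update preserves the order of configurations.

\begin{corollary}\label{cor:sim}
Let $1\le q\le4$.
\begin{enumerate}[(i)]
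\item On a finite graph of genus $g$ with $m$ edges and arbitrary parameters, an exact sample of $\phi$ can be produced with an expected number $O(q^gm^4)$ of updates.
\item On a periodic tessellation with periodic parameters, there is an algorithm which, given a finite $S\subset E$, stops almost surely and returns an exact sample on $S$ of the unique random cluster measure.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), run the dynamics from time $-2^k$ to time $0$, starting from the all open and the all closed configurations. Increase $k$, reusing the same random choices, until the two results agree. The common result has law $\phi$ \cite{PW}. The two runs are ordered, so the probability that they differ is at most $2m$ times the total variation distance bounded in Theorem~\ref{teo:mixing}. This gives the stated cost.

For (ii), attach to each edge a rate one Poisson process of negative times, with uniform marks. These are generated only when needed. Let $\Lambda_k$ be the set of edges within distance $k$ of $S$, and start with $k=1$.
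\begin{enumerate}[\indent Step 1:]
\item generate the missing updates of the edges of $\Lambda_k$ in the time interval $[-k,0]$;
\item apply all updates of this region and interval to the all open configuration with wired boundary condition, obtaining $X_k^+$;
\item apply them to the all closed configuration with free boundary condition, obtaining $X_k^-$;
\item if $X_k^+=X_k^-$ on $S$, return this value; otherwise increase $k$ by one and go to Step 1.
\end{enumerate}
By monotonicity, $X_k^+$ decreases to a limit $X^+$ and $X_k^-$ increases to a limit $X^-\le X^+$. The law of $X_k^+$ dominates $\phi^1_{\Lambda_k}$. For fixed $l$ and $k\ge l$, it is dominated on $\Lambda_l$ by the wired dynamics of $\Lambda_l$ run for time $k$, whose law tends to $\phi^1_{\Lambda_l}$. So $X^+$ has law $\phi^1$, and in the same way $X^-$ has law $\phi^0$.

By Theorem~\ref{teo:unique}, $X^+=X^-$ almost surely. Hence the algorithm stops and returns the restriction of $X^+$ to $S$.
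\end{proof}

The configuration $X^+$ does not depend on $S$ and commutes with translations. So the measure is a finitary factor of independent variables. We do not bound the expected running time in (ii).

\section{Applications to the Potts model}

For an integer $q$ and interactions $J_e>0$, the Potts model gives a coloring of the vertices with $q$ colors the weight $\exp(\sum J_e)$, where the sum runs over the monochromatic edges. Its partition function is $Z_G$ with $v_e=e^{J_e}-1$. A sample is obtained by coloring the clusters of $\phi$ independently and uniformly. In infinite volume, the same rule applied to $\phi^0$ gives the Potts measure with free boundary condition \cite{Gr}.

\begin{corollary}
Let $q\in\{2,3,4\}$.
\begin{enumerate}[(i)]
\item On finite graphs of bounded genus, with arbitrary interactions $J_e>0$, the Potts model can be sampled exactly in expected polynomial time.
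\item On these graphs $Z_G$ has a fully polynomial randomized approximation scheme. This holds for every real $q\in[1,4]$.
\item On a periodic tessellation of the plane with periodic interactions, the free Potts measure can be simulated perfectly on every finite set of vertices.
\end{enumerate}
\end{corollary}

\begin{proof}
An update needs one connectivity test, so (i) follows from Corollary~\ref{cor:sim}.

For (ii), add the edges one at a time. If $H+e$ is a subgraph of $G$, then $Z_{H+e}/Z_H$ is the mean of a random variable under the random cluster measure of $H$. This variable equals $1+v_e$ if the ends of $e$ are connected, and $1+v_e/q$ otherwise. Its two values differ by a factor of at most $4$. Estimate each mean from $O(m/\varepsilon^2)$ independent exact samples. By Chebyshev's inequality, $q^{|V|}$ times the product of the estimates is within a factor $1\pm\varepsilon$ of $Z_G$ with probability at least $3/4$.

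For (iii), let $W$ be the finite set of vertices. Reveal $X^+$ on larger and larger balls, always with the same Poisson processes. Stop when at most one cluster of the ball meets both $W$ and the boundary of the ball. By (F4) this happens almost surely. At that moment we know which vertices of $W$ lie in the same cluster of $X^+$, and we color these classes independently and uniformly.
\end{proof}

Two questions are not settled here. Theorem~\ref{teo:unique} excludes phase coexistence, but we have not proved that there is no infinite cluster at the critical point of a general periodic tessellation. For $q>4$ the Glauber dynamics can be slow, but another algorithm might still be polynomial on planar graphs.

\begin{thebibliography}{DGHMT}
\bibitem[ALOV]{ALOV} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid, \emph{Ann. of Math.} 199 (2024).
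\bibitem[BKW]{BKW} R. Baxter, S. Kelland, F. Wu, Equivalence of the Potts model or Whitney polynomial with an ice-type model, \emph{J. Phys. A} 9 (1976).
\bibitem[BS]{BS} A. Blanca, A. Sinclair, Random-cluster dynamics in $\mZ^2$, arXiv:1510.06762.
\bibitem[BH]{BH} P. Br\"and\'en, J. Huh, Lorentzian polynomials, \emph{Ann. of Math.} 192 (2020).
\bibitem[BK]{BK} R. Burton, M. Keane, Density and uniqueness in percolation, \emph{Comm. Math. Phys.} 121 (1989).
\bibitem[DM]{DM} E. De Santis, A. Maffei, Perfect simulation for the infinite random cluster model, Ising and Potts models at low or high temperature, \emph{Probab. Theory Related Fields} 164 (2016).
\bibitem[DGHMT]{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).
\bibitem[DLM]{DLM} H. Duminil-Copin, J.-H. Li, I. Manolescu, Universality for the random-cluster model on isoradial graphs, \emph{Electron. J. Probab.} 23 (2018).
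\bibitem[DRT]{DRT} H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, \emph{Ann. of Math.} 189 (2019).
\bibitem[DST]{DST} H. Duminil-Copin, V. Sidoravicius, V. Tassion, Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$, \emph{Comm. Math. Phys.} 349 (2017).
\bibitem[GL1]{GL1} R. Gheissari, E. Lubetzky, Mixing times of critical two-dimensional Potts models, \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem[GL2]{GL2} R. Gheissari, E. Lubetzky, Quasi-polynomial mixing of critical two-dimensional random cluster models, \emph{Random Structures Algorithms} 56 (2020).
\bibitem[GlL]{GlL} A. Glazman, P. Lammers, Delocalisation and continuity in 2D: loop O(2), six-vertex, and random-cluster models, \emph{Comm. Math. Phys.} (2025).
\bibitem[GJ1]{GJ1} L. A. Goldberg, M. Jerrum, Approximating the partition function of the ferromagnetic Potts model, \emph{J. ACM} 59 (2012).
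\bibitem[GJ2]{GJ2} L. A. Goldberg, M. Jerrum, Inapproximability of the Tutte polynomial of a planar graph, \emph{Comput. Complexity} 21 (2012).
\bibitem[GRST]{GRST} N. Gozlan, C. Roberto, P.-M. Samson, P. Tetali, Transport proofs of some discrete variants of the Pr\'ekopa--Leindler inequality, \emph{Ann. Sc. Norm. Super. Pisa} 22 (2021).
\bibitem[Gr]{Gr} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem[GuJ]{GuJ} H. Guo, M. Jerrum, Random cluster dynamics for the Ising model is rapidly mixing, \emph{Ann. Appl. Probab.} 28 (2018).
\bibitem[HS]{HS} M. Harel, Y. Spinka, Finitary codings for the random-cluster model and other infinite-range monotone models, arXiv:1808.02333.
\bibitem[JS]{JS} M. Jerrum, A. Sinclair, Polynomial-time approximation algorithms for the Ising model, \emph{SIAM J. Comput.} 22 (1993).
\bibitem[LY]{LY} J. Liu, Y. Yin, Approximating \#BIS in $\exp(\tilde O(n^{1/3}))$ time, arXiv:2611.06657.
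\bibitem[OA]{OA} OpenAI, preprint on the approximate counting of common bases of two matroids, 2026 (cited from memory).
\bibitem[PW]{PW} J. Propp, D. Wilson, Exact sampling with coupled Markov chains and applications to statistical mechanics, \emph{Random Structures Algorithms} 9 (1996).
\bibitem[Ra]{Ra} A. Raoufi, Translation-invariant Gibbs states of the Ising model: general setting, \emph{Ann. Probab.} 48 (2020).
\bibitem[Sh]{Sh} S. Sheffield, \emph{Random Surfaces}, Ast\'erisque 304 (2005).
\bibitem[Ul]{Ul} M. Ullrich, Rapid mixing of Swendsen--Wang and single-bond dynamics in two dimensions, arXiv:1202.6321.
\end{thebibliography}

\end{document}
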